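# Regularity and the sharp exponential Hessian estimate for $(n-1)$-convex viscosity solutions of the special Lagrangian equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $(n-1)$-convex viscosity solution of the special Lagrangian equation in $B_1\subset\mathbb R^n$, of any phase, is analytic and satisfies $|D^2u(0)|\le C\exp(C\operatorname{osc}u)$. This covers all convex solutions and, up to sign, all solutions of critical or supercritical phase. The linear exponent is optimal, and regularity fails for $(n-2)$-convex solutions.

## 1. Introduction

Let $n\ge3$, and let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $D^2u$. We study

$$F(D^2u):=\sum_{i=1}^n\arctan\lambda_i=\Theta,\tag{1.1}$$

where $\Theta$ is constant. The critical phase is $\Theta_c=(n-2)\pi/2$. Write $\sigma_j$ for the elementary symmetric functions of the eigenvalues. A continuous function $u$ is *$k$-convex* if $\sigma_1(D^2P),\dots,\sigma_k(D^2P)\ge0$ for every quadratic $P$ that touches $u$ locally from above. Thus $n$-convex means convex.

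### Previous results

Viscosity solutions of (1.1) are known to be analytic in the following cases:

* $u$ is convex (Chen–Shankar–Yuan [CSY]);
* $|\Theta|\ge\Theta_c$ (Warren–Yuan [WaY2], Wang–Yuan [WY]);
* $-\Theta_c<\Theta<\pi/2$ and $D^2u\ge-\tan\frac{\pi/2-\Theta}{n-1}\,I$ (Mooney–Shankar [MS]).

For $\pi/2\le\Theta<\Theta_c$, no negative lower bound on the Hessian implies regularity [MS]. Zhou [Z] proved a priori estimates for *smooth* solutions of general phase under constraints of $(n-1)$-convexity type; see also Fung [F]. Such estimates do not by themselves give regularity, because approximation by smooth solutions obeying the constraint is unavailable at subcritical phases.

The known effective estimates have the form $|D^2u(0)|\le C\exp(CM^p)$, where $M$ bounds the gradient or the oscillation in $B_1$.

* For convex solutions and for supercritical phases, [CSY] and [WY] give $p=2n-2$.
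* Ding [D] obtained $p=n$ for convex solutions. His method also covers supercritical phases, but not the critical phase.
* At the critical phase, [WY] gives $p=2n-4$.
* The exponent $p=1$ is known in dimension two [WaY1] and in the Mooney–Shankar class above, where only one eigenvalue can be large.

Mooney and Shankar showed that $p<1$ is impossible for convex solutions with $\Theta\ge\pi/2$. They asked whether exponential dependence holds at the critical phase.

### New results

**Theorem 1.** *Let $u$ be an $(n-1)$-convex viscosity solution of (1.1) in $B_1\subset\mathbb R^n$, $n\ge3$. Then $u$ is real analytic, and*

$$|D^2u(0)|\le C\exp\big(C\operatorname{osc}_{B_1}u\big)\tag{1.2}$$

*with $C=C(n,\Theta)$. If $u$ is convex, then $C$ depends only on $n$.*

A matrix with $F\ge\Theta_c$ has $\sigma_1,\dots,\sigma_{n-1}\ge0$ [WY, Lemma 2.1]. Applying Theorem 1 to $\pm u$ therefore answers the question of Mooney and Shankar in every dimension.

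**Corollary 2.** *Every viscosity solution of (1.1) in $B_1$ with $|\Theta|\ge\Theta_c$ satisfies (1.2).*

Theorem 1 weakens the hypothesis of [CSY] and strengthens its conclusion. Section 6 shows that both changes are optimal. For nonconvex solutions we do not claim that $C(n,\Theta)$ stays bounded as $\Theta\to\Theta_c$; the critical phase is treated by a separate argument.

### Method

We use the rotation of Yuan [Y] in the Legendre form of [CSY]. Lemma 3.1 is a version of the Jacobi inequalities of [WY, Z] that allows vertical tangent directions. Harnack chains in rotated coordinates were used in [D, MS]. We find a chain of length $O(M)$ by Łojasiewicz's argument for gradient flows.

At the critical phase there is no uniform semiconvexity. There we first bound $\lambda_{n-2}$, using a new superharmonic function. That bound permits an exponentially small rotation, which produces a superharmonic function attached to a fixed direction. We then integrate along a tube of length $O(M)$ in that direction.

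For the monotonicity formula, the mean value inequality, Allard's theorem and the Federer–Fleming isoperimetric inequality, see [S]. We write $\langle p\rangle=(1+|p|^2)^{1/2}$.

## 2. Preliminaries

### 2.1. Admissible lists

Call a finite list of real numbers $(c_i)$ *admissible* if $\sum c_it_i^2\ge0$ whenever $\sum t_i=0$. Admissible lists of a given length form a closed convex cone. Admissibility is preserved by increasing entries and by passing to sublists. It implies $c_i+c_j\ge0$ for $i\ne j$, and therefore

$$\sum_{i,j}c_i\tau_{ij}^2\ge0\quad\text{for every trace-free symmetric matrix }\tau.\tag{2.1}$$

**Lemma 2.1.** *For $c_1\ge\dots\ge c_N$ with $N\ge2$, the following are equivalent:*

(a) *$c$ is admissible;*

(b) *$\sigma_k(c)\ge0$ for $1\le k\le N-1$;*

(c) *either $c_N\ge0$, or $c_{N-1}>0>c_N$ and $\sum_i1/c_i\le0$.*

*Proof.* Let $A$ be the compression of $\operatorname{diag}(c)$ to $\{\sum t_i=0\}$. Then

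$$\det(sI+A)=\frac1N\sum_i\prod_{j\ne i}(s+c_j)=\frac1N\sum_{k<N}(N-k)\sigma_k(c)s^{N-1-k}.$$

We have $A\ge0$ exactly when all these coefficients are nonnegative, so (a) and (b) are equivalent.

If $c_N<0$, both (a) and (c) require $c_{N-1}>0$. The minimum of $\sum_{i<N}c_it_i^2$ subject to $\sum_{i<N}t_i=-t_N$ is then $t_N^2/\sum_{i<N}c_i^{-1}$. So (a) and (c) are equivalent. ∎

**Lemma 2.2.** *The set $\mathcal K=\{A:\lambda(A)\text{ is admissible and }F(A)\ge\Theta\}$ is closed, convex, and stable under adding nonnegative matrices.*

*Proof.* Only convexity needs proof. By Davis's theorem on spectral convexity [Da], it suffices to treat vectors of eigenvalues.

Take two distinct admissible vectors and add $\varepsilon>0$ to all their entries. Consider $f=\sum\arctan\lambda_i$ on the segment joining them, which has direction $\xi$. With $t_i=\xi_i/(1+\lambda_i^2)$ we have $f'=\sum t_i$ and $f''=-2\sum\lambda_it_i^2$. Hence $f''<0$ at every critical point, and $f$ attains its minimum at an endpoint. Let $\varepsilon\to0$. ∎

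### 2.2. Angles and their Laplacians

The gradient graph $L=\{(x,y):y=Du(x)\}$ of a smooth solution is minimal [HL]. Its metric is $g=I+(D^2u)^2$, and its Laplace–Beltrami operator is $\Delta=g^{ij}\partial_{ij}$. We write $\nabla$ for the gradient on $L$ and $D$ for Euclidean derivatives.

Write $\lambda_i=\cot\phi_i$ with $0<\phi_1\le\dots\le\phi_n<\pi$. Suppose $\alpha>0$ and $\phi_n+\alpha<\pi$. The rotation

$$(x,y)\mapsto(x\cos\alpha+y\sin\alpha,\,-x\sin\alpha+y\cos\alpha)$$

locally represents $L$ as the gradient graph of a function $w$ with

$$D^2w=\cot\alpha\,I-\frac1{\sin\alpha}(\cos\alpha\,I+\sin\alpha\,D^2u)^{-1}.\tag{2.2}$$

The eigenvalues of $D^2w$ are $\mu_i=\cot(\phi_i+\alpha)$, so $F(D^2w)=\Theta-n\alpha$.

Now fix $\alpha\ge0$, let $w$ be any smooth solution of constant phase, and define $\phi_i$ by $\mu_i=\cot(\phi_i+\alpha)$. Suppose $D^2w(0)$ is diagonal, and put

$$h_{ijk}=\frac{w_{ijk}}{\langle\mu_i\rangle\langle\mu_j\rangle\langle\mu_k\rangle},\qquad\kappa_{ij}=\cot(\phi_j-\phi_i)=\frac{1+\mu_i\mu_j}{\mu_i-\mu_j}.$$

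Differentiating the equation gives, at $0$ and for each constant vector $e$,

$$\sum_jh_{jjk}=0,\qquad\Delta w_{ee}=2\sum_{j,k}\frac{\mu_jw_{ejk}^2}{\langle\mu_j\rangle^2\langle\mu_k\rangle^2}.\tag{2.3}$$

Fix $i$ and let $J=\{j:\mu_j(0)\ne\mu_i(0)\}$. For $j\in J$ put $\ell_j(z)=\sum_kw_{ijk}(0)z_k/(\mu_i-\mu_j)$, with eigenvalues evaluated at $0$. Let $q(z)$ be the Rayleigh quotient of $D^2w(z)$ at the vector $e_i+\sum_{j\in J}\ell_j(z)e_j$. Then

$$q=w_{ii}+\sum_{j\in J}(\mu_i-\mu_j)\ell_j^2+O(|z|^3).$$

Set $\hat\phi_i=\operatorname{arccot}q-\alpha$. By (2.3), at $0$,

$$-\tfrac12\Delta\hat\phi_i=\sum_{j\ne i}\sum_k\mu_jh_{ijk}^2+\sum_{j\in J}\sum_k\frac{1+\mu_j^2}{\mu_i-\mu_j}h_{ijk}^2.$$

Consequently, *if $h_{ijk}=0$ for all $j\notin J\cup\{i\}$ and all $k$*, then at $0$

$$|\nabla\hat\phi_i|^2=\sum_kh_{iik}^2,\qquad\Delta\hat\phi_i=-2\sum_{j\in J}\sum_k\kappa_{ij}h_{ijk}^2.\tag{2.4}$$

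## 3. Regularity in rotated coordinates

Fix $\alpha\in(0,\pi/4]$. In any dimension, let $\mathcal S$ be the set of symmetric matrices with eigenvalues $\cot(\phi_i+\alpha)$, where $0\le\phi_i\le\pi-2\alpha$ and the list $(\cot\phi_i)_{\phi_i>0}$ is admissible. This set is compact, and

$$B\in\mathcal S,\quad B\le B'\le\cot\alpha\,I\quad\Longrightarrow\quad B'\in\mathcal S.\tag{3.1}$$

Let $\mathcal W$ be the class of $C^{1,1}$ functions $w$ such that, almost everywhere, $D^2w\in\mathcal S$ and $F(D^2w)$ equals a constant.

We use the following standard fact.

**(J)** Suppose $w_k\in C^{1,1}$ converge locally uniformly to $w$, and $D^2w_k$ lies a.e. in a compact set $\mathcal C$. Then, wherever $w$ is twice differentiable, $B\le D^2w\le B'$ for some $B,B'\in\mathcal C$.

Indeed, let $P$ be the second-order Taylor polynomial of $w$ at $z_0$. For large $k$, the function $w_k-P-\varepsilon|z-z_0|^2$ has a local maximum near $z_0$. Jensen's lemma [CIL, Lemma A.3] gives $B\in\mathcal C$ with $B\le D^2P+3\varepsilon I$. Let $\varepsilon\to0$. The other inequality is symmetric.

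**Lemma 3.1.** *Let $n\ge3$, and let $w\in\mathcal W$ be smooth on a connected open set. Then either $\phi_1\equiv0$, or $\phi_1>0$ everywhere and $\Delta\phi_1^{1/3}\le0$ in the viscosity sense.*

*Proof.* Suppose a smooth function touches $\phi_1$ from below at a point, which we take as the origin. Diagonalize $D^2w(0)$, and let $m$ be the multiplicity of $\mu_1(0)$.

A single smooth function then touches $w_{\xi\xi}$ from above at $0$ for all unit $\xi\in\operatorname{span}(e_1,\dots,e_m)$. As in [BCD], it follows that $w_{ijk}=\delta_{ij}w_{11k}$ at $0$ for $i,j\le m$. In particular, $h_{1jk}=0$ for $1<j\le m$. Thus (2.4) applies to $\hat\phi_1$, which touches $\phi_1$ from above at $0$.

*Case $\phi_1(0)>0$.* We claim that the list

$$\Big(\frac1{n\phi_1},\kappa_{1,m+1},\dots,\kappa_{1n}\Big)$$

is admissible. This is clear unless $\phi_n-\phi_1>\pi/2$. In that case Lemma 2.1 gives $\phi_{n-1}<\pi/2$ and $\sum\tan\phi_j\le0$. Since $\tan'\ge1$,

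$$\sum_{j>m}\frac1{\kappa_{1j}}=\sum_{j=1}^n\tan(\phi_j-\phi_1)\le\sum_{j=1}^n\tan\phi_j-n\phi_1\le-n\phi_1.$$

The claim follows from Lemma 2.1(c). Apply (2.1) to $\tau_{jk}=h_{1jk}$ with $j,k\in\{1,m+1,\dots,n\}$. This gives

$$\Delta\hat\phi_1\le\frac2{n\phi_1}|\nabla\hat\phi_1|^2\quad\text{at }0.$$

As $n\ge3$, we get $\Delta\hat\phi_1^{1/3}(0)\le0$. This proves the viscosity inequality in $\{\phi_1>0\}$.

*Case $\phi_1(0)=0$.* The zero function touches $\phi_1$ from below at every such point, and $h_{11k}=0$ there. The list $(\kappa_{1j})_{j>m}=(\cot\phi_j)_{j>m}$ is admissible, so (2.1) gives $\Delta\hat\phi_1(0)\le0$.

Since $\hat\phi_1\ge0=\hat\phi_1(0)$, its Hessian vanishes at $0$, and then so does its cubic Taylor term. Hence $\phi_1^{1/3}=O(|z|^{4/3})$.

If $\{\phi_1>0\}$ and $\{\phi_1=0\}$ were both nonempty, some ball in the first set would have a boundary point in the second. Hopf's lemma would force linear growth of $\phi_1^{1/3}$ at that point, a contradiction. ∎

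**Proposition 3.2.** *In every dimension, each $w\in\mathcal W$ is analytic.*

*Proof.* The graph of $Dw$ is calibrated [HL], hence stationary. At any point $z_0$, the rescalings

$$w_r(z)=r^{-2}\big(w(z_0+rz)-w(z_0)-rDw(z_0)\cdot z\big)$$

subconverge in $C^1_{\rm loc}$ as $r\to0$. Every such blow-up belongs to $\mathcal W$, by (J) and (3.1).

If $\bar\Theta$ is the phase, the area element is $\operatorname{Re}(e^{-i\bar\Theta}\det(I+iD^2w_r))$. This is a linear combination of minors, so it converges weakly. By the monotonicity formula, each blow-up is homogeneous of degree two. If some blow-up is quadratic, the density is one. Allard's theorem and elliptic regularity then show that $w$ is analytic near $z_0$.

It therefore suffices to show that every entire $2$-homogeneous $w\in\mathcal W$ is quadratic. We use induction on the dimension $n$ and Federer's dimension reduction. Suppose the statement fails, and choose a counterexample for which the proper subspace

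$$E=\{e:\partial_ew\text{ is linear}\}$$

has maximal dimension.

At $z_0\notin E$, Euler's identity gives $z_0\cdot Dw_r(z)=Dw(z_0)\cdot z+O(r)$. So the subspace associated with a blow-up at $z_0$ contains $E\oplus\mathbb Rz_0$, and that blow-up is quadratic. Hence $w$ is analytic outside $E$. Its Hessian is invariant under dilations and under translations along $E$.

If $E$ is a hyperplane with normal $\nu$, then $D^2w$ is constant on each side, and the two values differ by a multiple of $\nu\otimes\nu$. Strict monotonicity of $F$ makes them equal. If $n=2$ and $E=\{0\}$, the graph is a cone over a closed geodesic, hence a plane. Both cases contradict the choice of $w$.

In the remaining case, $n\ge3$ and $\mathbb R^n\setminus E$ is connected. By the invariances, $\phi_1$ attains its minimum on this set. Lemma 3.1 and the strong maximum principle show that $\mu_1$ is constant.

Thus $v=\mu_1|z|^2/2-w$ is convex and $\det D^2v=0$ a.e. By the area formula, $Dv(\mathbb R^n)$ is a null set. It contains $0$, and it lies between the convex set $\{v^*<\infty\}$ and the interior of that set, where $v^*$ is the Legendre transform. It therefore lies in a hyperplane through $0$.

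After an orthogonal change of variables, $w=\mu_1z_1^2/2+w'(z_2,\dots,z_n)$. Admissibility passes to sublists, so $w'\in\mathcal W$. By induction $w'$ is quadratic, a contradiction. ∎

## 4. Convex solutions and noncritical phases

In this section we prove Theorem 1 when $u$ is convex or $\Theta\ne\Theta_c$. Replacing $u$ by $r^{-2}u(rx)$ and letting $r\uparrow1$, we may assume that $u$ is a solution near $\overline B_1$.

### 4.1. Semiconvexity

Since $n-1>n/2$, the function $u$ is twice differentiable a.e. and its distributional Hessian is a Radon measure [CT]. The density $A$ of the absolutely continuous part is the pointwise Hessian. Therefore $A\in\mathcal K$ and $F(A)=\Theta$ a.e.

By Alberti's theorem [A], the singular part of the derivative of a $BV$ map has a rank-one polar matrix. Here that matrix is symmetric, and it has nonnegative trace because $u$ is subharmonic. So the singular part of $D^2u$ is nonnegative. By Lemma 2.2, the mollifications of $u$ satisfy

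$$D^2u_\varepsilon\in\mathcal K.\tag{4.1}$$

If $\Theta>\Theta_c$, then $\arctan\lambda_n(A)\ge\Theta-(n-1)\pi/2>-\pi/2$. If $\Theta<\Theta_c$ and $\lambda_n(A)<0$, then $\lambda_j\ge|\lambda_n|$ for $j<n$, and so $\arctan|\lambda_n|\le\Theta/(n-2)<\pi/2$.

Thus $D^2u\ge-KI$ for some $K=K(n,\Theta)\ge0$. For convex $u$ we take $K=0$. In the rest of this section, constants depend only on $n$ and $K$.

### 4.2. Analyticity

Choose $\alpha\in(0,\pi/4]$ with $\cot2\alpha=K$. Following [CSY], put

$$U=\sin\alpha\,u+\tfrac12\cos\alpha\,|x|^2,\qquad v(z)=\max_{x\in\overline B_1}\big(z\cdot x-U(x)\big),\qquad w=\tfrac12\cot\alpha\,|z|^2-\frac v{\sin\alpha}.$$

Then $D^2U\ge(2\cos\alpha)^{-1}I$. Hence the maximizer $X=Dv$ is $2\cos\alpha$-Lipschitz, and $-\cot\alpha\,I\le D^2w\le\cot\alpha\,I$.

The set $\Omega=X^{-1}(B_1)$ is open. It is connected, because $X:\Omega\to B_1$ is a proper surjection whose fibers $\partial U(x)$ are convex.

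Apply the same construction to $u_\varepsilon$. Then $w_\varepsilon\to w$ and $X_\varepsilon\to X$ locally uniformly. By (2.2) and (4.1), on each compact subset of $\Omega$ we eventually have

$$D^2w_\varepsilon\in\mathcal S\cap\{F\ge\Theta-n\alpha\}.$$

By (J) and (3.1), the same inclusion holds for $D^2w$ a.e. in $\Omega$.

For the reverse inequality, let $v$ be twice differentiable at $z_0\in\Omega$. Put $x_0=X(z_0)$ and $H=D^2v(z_0)+\varepsilon I$. Insert $z=z_0+H^{-1}(x-x_0)$ into $U(x)\ge z\cdot x-v(z)$. Near $x_0$ this gives

$$U(x)\ge U(x_0)+z_0\cdot(x-x_0)+\tfrac12H^{-1}(x-x_0)\cdot(x-x_0).$$

The supersolution property of $u$ and (2.2) yield $F(\cot\alpha\,I-H/\sin\alpha)\le\Theta-n\alpha$. Letting $\varepsilon\to0$, we conclude that $w\in\mathcal W$ on $\Omega$.

By Proposition 3.2, $w$ is analytic. Since $X$ is onto, $\det D^2v\not\equiv0$, which means $\phi_1\not\equiv0$. Lemma 3.1 now gives $\phi_1>0$, that is, $D^2v>0$, throughout $\Omega$. So $X$ is an analytic diffeomorphism with inverse $DU$, and $u$ is analytic.

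### 4.3. A short Harnack chain

Let $M=1+\operatorname{osc}_{B_1}u$, so that $\operatorname{osc}_{B_1}U\le M$. Let $a$ maximize $U-64M|x|^2$ on $\overline B_1$. Then $|a|\le1/8$ and

$$0\le U(x)-U(a)-DU(a)\cdot(x-a)\le64M|x-a|^2.$$

By convexity,

$$|DU(x)-DU(a)|\le256M|x-a|\qquad\text{for }|x-a|\le\tfrac14.\tag{4.2}$$

We join $DU(0)$ to $DU(a)$ by a curve of length at most $64M$. We may assume $a\ne0$. Solve

$$\dot x=-(D^2U(x))^{-1}(x-a),\qquad x(0)=0.$$

Since $D^2U$ is positive and continuous, $|x(t)-a|$ decreases to zero. The curve $z=DU(x)$ satisfies $\dot z=-(x-a)$.

Put $\beta=U(a)-U(x)+DU(x)\cdot(x-a)$. Then $\dot\beta=-|x-a|^2$, and by convexity and (4.2),

$$0<\beta\le(DU(x)-DU(a))\cdot(x-a)\le256M|x-a|^2.$$

Hence

$$\int_0^\infty|\dot z|\,dt\le16\sqrt M\int_0^\infty\frac{-\dot\beta}{\sqrt\beta}\,dt=32\sqrt{M\beta(0)}\le64M.\tag{4.3}$$

On this curve $|X|\le1/4$. Since $X$ is $2$-Lipschitz, $B_{1/4}(z)\subset\Omega$ for each $z$ in its closure.

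The operator $\Delta$ is uniformly elliptic in the $z$ coordinates. Apply the weak Harnack inequality [CC, Theorem 4.8] to the supersolution $f=\phi_1^{1/3}$. There are constants $p,\rho>0$ such that, at these points $z$,

$$\|f\|_{L^p(B_{2\rho}(z))}\le C\inf_{B_\rho(z)}f.\tag{4.4}$$

To start the chain, let $r=\rho/(256M)$. By (4.2), $DU(B_r(a))\subset B_\rho(DU(a))$ and

$$\int_{B_r(a)}\operatorname{tr}D^2U\,dx\le256nM|B_r|.$$

So $\phi_1\ge c/M$ on at least half of $B_r(a)$. Since $D^2U\ge I/2$, the image of that half has measure at least $cM^{-n}$. By (4.4), $f\ge cM^{-C}$ on $B_\rho(DU(a))$.

By (4.3), we reach $DU(0)$ in at most $CM$ steps of length $\rho$. By (4.4), each step loses only a fixed factor. Thus $\phi_1\ge e^{-CM}$ at $x=0$. Since $|\lambda_i|\le\lambda_1\le1/\phi_1$, this proves (1.2).

## 5. The critical phase

Let $\Theta=\Theta_c$. Constants now depend only on $n$. The solution is analytic [WY], and it satisfies $\sup_{B_{1/4}}|Du|\le C(1+\operatorname{osc}_{B_1}u)$ [WaY2]. After rescaling and subtracting a linear function, it suffices to prove the following statement.

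> If $u$ is an analytic solution in $B_8$ with $Du(0)=0$ and $|Du|\le M$, where $M\ge2$, then $\lambda_1(0)\le e^{CM}$.

The equation reads $\sum\phi_i=\pi$. Hence $\phi_{n-2}\le\pi/3$, $\phi_{n-1}<\pi/2$ and $\phi_n\ge\pi/n$. Moreover $\sin\phi_n\le\sum_{j<n}\sin\phi_j$, and $\lambda$ is admissible. Therefore

$$\langle\lambda_n\rangle\le\langle\lambda_{n-1}\rangle\le(n-1)\langle\lambda_n\rangle.\tag{5.1}$$

Let $T_0=I$ and $T_k=\sigma_kI-T_{k-1}D^2u$ be the Newton tensors. They are divergence free, and $\operatorname{tr}(T_{k-1}D^2u)=k\sigma_k$. The $i$-th eigenvalue of $T_k$ is $\sigma_k$ of the list with $\lambda_i$ omitted. Lemma 2.1, applied to sublists, gives

$$T_k\ge0,\qquad\sigma_k\ge\lambda_1\sigma_{k-1}(\lambda_2,\dots,\lambda_n)\ge\dots\ge\lambda_1\cdots\lambda_k\qquad(k\le n-2).\tag{5.2}$$

Let $V=\prod\langle\lambda_i\rangle$ be the area element of $L$. For any function $\eta(x)$, (5.1) gives

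$$V|\nabla\eta|^2\le C\lambda_1\cdots\lambda_{n-2}|D\eta|^2\le C\sigma_{n-2}|D\eta|^2.\tag{5.3}$$

We also use the identity

$$\tan(A+B)=\tan A+\tan B+\tan A\tan B\tan(A+B).\tag{5.4}$$

### 5.1. A superharmonic function that controls $\lambda_{n-2}$

**Lemma 5.1.** *Let $\gamma_j=3^{\,j-n+1}$. Then*

$$f=\sum_{j=1}^{n-2}\frac{30^{-j}}{\gamma_j}\phi_j^{\gamma_j}$$

*is locally Lipschitz and weakly superharmonic on $L$.*

*Proof.* Put $a_j=30^{-j}\phi_j^{\gamma_j-1}$ for $j\le n-2$, and $a_{n-1}=a_n=0$. For $l<j\le n-2$ we have $3\gamma_l\le\gamma_j\le1/3$ and $\phi_j\le\pi/3$. Hence

$$\phi_j\frac{a_j}{a_l}\le\frac1{15}\phi_j^{3\gamma_l}\phi_l^{1-\gamma_l}\le\frac1{15}\max(\phi_j^3,\phi_l),\qquad\text{and so}\quad a_j\le\frac{a_l}3.\tag{5.5}$$

Each sum $\phi_1+\dots+\phi_k$ is locally semiconcave, being the minimum of the traces of $\operatorname{arccot}D^2u$ over $k$-planes. The function $f$ depends smoothly on these sums, with partial derivatives $a_k-a_{k+1}>0$. So $f$ is locally semiconcave, and it suffices to prove $\Delta f\le0$ a.e.

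By analyticity, the eigenvalue multiplicities are locally constant on an open set of full measure. Diagonalize $D^2u$ at a point of that set. Each $e_i$ extends to a smooth eigenvector field. Differentiating the eigenvector equation shows that

$$h_{ijk}=0\quad\text{if }i\ne j\text{ and }\phi_i=\phi_j,\tag{5.6}$$

and that $\phi_i$ agrees with $\hat\phi_i$ to second order. By (2.4) and $\gamma_i\le1/3$,

$$-\tfrac12\Delta f\ge\sum_{\phi_i<\phi_j}(a_i-a_j)\kappa_{ij}\sum_kh_{ijk}^2+\sum_i\frac{a_i}{3\phi_i}\sum_kh_{iik}^2.\tag{5.7}$$

In this sum $\kappa_{ij}\ge\lambda_j$, which is positive for $j<n$. We split the right side into nonnegative groups.

*Three distinct indices.* By (5.6) we may assume the three angles are distinct. Only $h_{ijn}^2$ with $i<j<n$ can have a negative coefficient. That coefficient is at least

$$(a_i-a_j)\lambda_j+(a_i+a_j)\lambda_n.$$

For $j=n-1$ this equals $a_i(\lambda_{n-1}+\lambda_n)\ge0$. For $j\le n-2$, Lemma 2.1(c) gives $\lambda_n\ge-\lambda_j/2$, so it is at least $(a_i-3a_j)\lambda_j/2\ge0$.

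*Repeated indices.* Fix $l$ and put $t_j=h_{jjl}$, so that $\sum t_j=0$. Discard the indices $j\ne l$ with $\phi_j=\phi_l$, for which $t_j=0$. The corresponding part of (5.7) is $\sum c_jt_j^2$, where

$$c_l=\frac{a_l}{3\phi_l},\qquad c_j=(a_l-a_j)\kappa_{lj}+\frac{a_j}{3\phi_j}\quad(j\ne l).$$

If $l=n-1$, all $c_j$ are nonnegative. The same holds if $l=n$, because for $j\le n-2$ we have $\pi-\phi_n+\phi_j\ge3\phi_j$, and hence $\kappa_{jn}\ge-1/(3\phi_j)$.

Let $l\le n-2$. Then $c_j>0$ for $j<n$, so we may assume $c_n<0$. Put $d_j=\phi_j-\phi_l$. Then $a_l/c_n=-\tan S$, where

$$S=\pi-\phi_n+\phi_l=\sum_{j<l}\phi_j+(n-l+1)\phi_l+\sum_{l<j<n}d_j<\frac\pi2.$$

For $j<l$ we have $c_j\ge a_l/\phi_j$. Thus

$$\sum_{j<n}\frac{a_l}{c_j}\le\sum_{j<l}\phi_j+3\phi_l+\sum_{l<j<n}\frac{\tan d_j}{1-a_j/a_l}.$$

For $l<j\le n-2$ we have $\tan d_j\le2\phi_j$ and $\max(\phi_j^3,\phi_l)\le5(d_j^3+\phi_l)$. So (5.5) gives

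$$\frac{\tan d_j}{1-a_j/a_l}\le\tan d_j+3\phi_j\frac{a_j}{a_l}\le\tan d_j+d_j^3+\phi_l.$$

Therefore

$$\sum_{j<n}\frac{a_l}{c_j}\le\sum_{j<l}\phi_j+(n-l+1)\phi_l+\tan d_{n-1}+\sum_{l<j\le n-2}(\tan d_j+d_j^3)\le\tan S.$$

The last inequality follows from (5.4), by starting with the largest difference $d_{n-1}$ and adding the other summands of $S$ one at a time. Hence $\sum1/c_j\le0$, and Lemma 2.1 gives $\sum c_jt_j^2\ge0$. ∎

### 5.2. The bound for $\lambda_{n-2}$

**Proposition 5.2.** *We have $\phi_{n-2}\ge e^{-CM}$ in $B_3$, and $\int_{B_6}V\,dx\le CM^n$.*

*Proof.* We run Moser's iteration on the gradient graph $\tilde L$ of $u/M$. Tildes denote quantities associated with $u/M$, and $\tilde L_r$ is the part of $\tilde L$ over $B_r$. Put $\nu_i=\lambda_i/M$ and $Q=\sum_{k=0}^{n-2}\tilde\sigma_k$. By (5.1) and (5.2),

$$\tilde V\le CQ\langle\nu_n\rangle^2.\tag{5.8}$$

**Step 1: a Sobolev inequality.** If $\nu_n\le-1$, then all $|\nu_i|\ge1$ and $\tilde V\le-2^{n/2}\tilde\sigma_n$. Otherwise $|\nu_n|\le C$, and $|\tilde\sigma_n|\le\tilde V\le CQ$. In both cases,

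$$\tilde V\le CQ-2^{n/2}\tilde\sigma_n.\tag{5.9}$$

The right side times $dx$ is the restriction to $\tilde L$ of a constant-coefficient $n$-form $\varpi$ on $\mathbb R^{2n}$.

Let $E\subset\tilde L$ be a smooth compact domain. The Federer–Fleming inequality gives an integral current $\Sigma$ with $\partial\Sigma=\partial E$ and mass at most $C|\partial E|^{n/(n-1)}$. Since $\varpi$ is exact,

$$|E|\le\int_E\varpi=\Sigma(\varpi)\le C|\partial E|^{n/(n-1)}.$$

By the coarea formula and Hölder's inequality, compactly supported Lipschitz functions satisfy

$$\|\zeta\|_{L^{2n/(n-2)}(\tilde L)}\le C\|\tilde\nabla\zeta\|_{L^2(\tilde L)}.\tag{5.10}$$

**Step 2: a Poincaré-type inequality.** For Lipschitz $G\ge0$ and $r\le6$ we claim that

$$\int_{\tilde L_r}G\le C\int_{B_{r+1}}G\,dx+C\int_{\tilde L_{r+1}}|\tilde\nabla G|.\tag{5.11}$$

The $i$-th eigenvalue of $\tilde T_{k-1}$ has size at most $C\tilde V/\langle\nu_i\rangle$. So $|\tilde T_{k-1}DG|\le C\tilde V|\tilde\nabla G|$. Integrate $k\tilde\sigma_k=\operatorname{div}(\tilde T_{k-1}Du/M)$ by parts against $\eta^2G$, where $\eta\ge0$ is a cutoff. Since $|Du|\le M$,

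$$\Big|\int\eta^2G\tilde\sigma_k\,dx\Big|\le C\int_{\tilde L}\eta^2|\tilde\nabla G|+C\int\eta|D\eta|\,G\,|\tilde T_{k-1}|\,dx.\tag{5.12}$$

For $k\le n-2$ we have $|\tilde T_{k-1}|\le C\tilde\sigma_{k-1}$. Induction on $k$, with nested cutoffs, bounds $\int_{B_{r+1/2}}GQ\,dx$ by the right side of (5.11).

For $k=n$, (5.8) gives $|\tilde T_{n-1}|\le C\tilde V/\langle\nu_n\rangle\le C(Q\tilde V)^{1/2}$. Multiply (5.9) by $\eta^2G$, with $\eta$ supported in $B_{r+1/2}$, and integrate. Apply (5.12) and absorb $\frac12\int\eta^2G\tilde V\,dx$ by Young's inequality. This proves (5.11).

Taking $G=1$ gives $|\tilde L_6|\le C$. Since $V\le M^n\tilde V$, the volume bound follows.

**Step 3: iteration.** Let $b=-\log f$, with $f$ from Lemma 5.1. Then $\Delta b\ge|\nabla b|^2$ weakly, and

$$c\,\phi_{n-2}^{1/3}\le f\le C\phi_{n-2}^{\gamma_1}.\tag{5.13}$$

Choose $b_0=\log M+C$ so that $b>b_0$ implies $\lambda_{n-2}\ge M$. Put $G=1+(b-b_0)_+/M$. For $p\ge0$, testing with $\eta^2G^p$ gives

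$$\int_L\eta^2G^p|\nabla b|^2\le4\int_LG^p|\nabla\eta|^2.$$

On $\{b>b_0\}$ we have $\tilde V\le CM^{2-n}V$ and $|\tilde\nabla G|\le M|\nabla G|=|\nabla b|$. Everywhere, (5.3) gives $V|\nabla\eta|^2\le CM^{n-2}\tilde V|D\eta|^2$. The powers of $M$ cancel:

$$\int_{\tilde L}\eta^2G^p|\tilde\nabla G|^2\le C\int_{\tilde L}G^p|D\eta|^2.\tag{5.14}$$

With $p=0$ this gives $\int_{\tilde L_5}|\tilde\nabla G|\le C$. By (5.13), $G\le C(1+\nu_1)\le C\tilde V$, so $\int_{B_5}G\,dx\le C$. Then (5.11) gives $\int_{\tilde L_4}G\le C$.

Let $\chi=n/(n-2)$. Since $G\ge1$, (5.10) and (5.14) imply

$$\Big(\int_{\tilde L}(\eta^2G^p)^\chi\Big)^{1/\chi}\le Cp^2\int_{\tilde L}G^p|D\eta|^2\qquad(p\ge1).$$

Iterate with $p=\chi^j$ on the balls of radii $3+2^{-j}$. This gives $\sup_{B_3}G\le C\int_{\tilde L_4}G\le C$. Hence $b\le CM$ in $B_3$, and (5.13) completes the proof. ∎

### 5.3. A superharmonic function for a fixed direction

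Choose coordinates so that $D^2u(0)e_1=\lambda_1(0)e_1$. Let $\delta=e^{-CM}<1$ be the bound from Proposition 5.2, and put $\alpha=\delta^5/(20n)$.

**Lemma 5.3.** *In $B_3$ the function*

$$P=(\cos\alpha\,I+\sin\alpha\,D^2u)^{-1}e_1\cdot e_1$$

*is smooth and satisfies $\Delta P\le0$ and $P\ge g^{11}>0$.*

*Proof.* Since $\pi-\phi_n\ge2\delta$, we have $\phi_n+\alpha<\pi$. The inverse matrix above has eigenvalues $\sin\phi_j/\sin(\phi_j+\alpha)\ge\sin^2\phi_j$. This gives $P\ge g^{11}$.

By (2.2), $P=\cos\alpha-\sin\alpha\,w_{11}$. By (2.3) and (2.1), it suffices to show that the list $(\cot(\phi_j+\alpha))_j$ is admissible. We may assume $\phi_n+\alpha>\pi/2$. Put

$$A=\phi_{n-1}+\alpha,\qquad Y=\sum_{j\le n-2}(\phi_j+\alpha),\qquad B=Y-n\alpha.$$

Then $A+B=\pi-\phi_n-\alpha<\pi/2$. Also $A\ge\delta$, $B\ge\delta/2$ and $Y\le\pi/2-\delta/2$. Consequently

$$\tan Y\le\tan B+10n\alpha\delta^{-2}=\tan B+\delta^3/2.$$

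By (5.4),

$$\sum_{j<n}\tan(\phi_j+\alpha)\le\tan A+\tan Y\le\tan(A+B)=-\tan(\phi_n+\alpha).$$

Lemma 2.1(c) applies. ∎

### 5.4. A local mass bound

**Lemma 5.4.** *For every $y_0\in\mathbb R^n$,*

$$\int_{B_2\cap\{|Du-y_0|\le1\}}\sigma_{n-2}\,dx\le C.$$

*Proof.* The argument follows the idea of Trudinger's necessary condition for prescribed curvature equations [T].

Let $\hat u$ be a smooth regularized maximum of $u-y_0\cdot x$ and $\Lambda(|x|^2-9)$. For large $\Lambda$, it equals the first function on $B_2$ and the second near $\partial B_4$. Its Hessian is a nonnegative multiple of $D^2u$ plus a nonnegative matrix, so its eigenvalues are admissible.

Put $p=D\hat u$ and $k=n-2$. With the Newton tensors of $\hat u$,

$$\operatorname{div}\frac{T_{k-1}p}{\langle p\rangle^k}=k\,\frac{\sigma_k+T_kp\cdot p}{\langle p\rangle^{k+2}}\ge\frac{k\sigma_k}{\langle p\rangle^{k+2}}\ge0.$$

On $\partial B_4$ we have $|T_{k-1}|\le C\Lambda^{k-1}$ and $|p|=8\Lambda$. The flux is therefore bounded independently of $\Lambda$. Integrate over $B_4$. ∎

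### 5.5. Integration along a tube

Now put $b=-\log P$, so that $\Delta b\ge|\nabla b|^2$ in $B_3$. Write $Du=y=(y_1,y')$, and let $\varepsilon=\sqrt{g^{11}}$. Lemma 5.3 gives

$$\varepsilon\le\min(1,e^{-b/2})\le e^{-b/20}.$$

We have $\nabla y_i\cdot\nabla y_j=\delta_{ij}-g^{ij}$ and $\nabla y_1\cdot\nabla x_j=\nabla x_1\cdot\nabla y_j$. Hence

$$|\nabla y_1|^2=1-\varepsilon^2,\qquad|\nabla y_1\cdot\nabla y_j|\le\varepsilon\ \ (j>1),\qquad|\nabla y_1\cdot\nabla x_j|\le\varepsilon\ \ (j\ge1).\tag{5.15}$$

Let $\psi(t)=\log(1+e^t)$. Then $0<\psi''\le\psi'\le1$, and both $\psi$ and $\psi'$ are at most $e^t$. Define

$$s=y_1+\frac b{20}-2M,\qquad\omega=e^{-|y'|},\qquad W=\omega\,\psi'(y_1)\,\psi'(s).$$

Since $y_1\le M$,

$$\varepsilon\,\psi(s)\le e^{-M},\qquad\varepsilon\,\psi'(s)\le e^{-M}.\tag{5.16}$$

Fix a cutoff $\eta(x)$ that is supported in $B_2$ and equals one on $B_1$. Cover $\{|y_1|\le M\}$ by unit balls centered on a lattice. Then (5.3) and Lemma 5.4 give

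$$\int_L\omega|\nabla\eta|^2\le C\int_{B_2}e^{-|y'|}\sigma_{n-2}\,dx\le CM.\tag{5.17}$$

The inequality for $b$ implies $\int_L\zeta^2|\nabla b|^2\le4\int_L|\nabla\zeta|^2$ for compactly supported Lipschitz $\zeta$. Take $\zeta=\eta\sqrt W$ and use $|\nabla\log W|\le3+|\nabla b|/20$. We get

$$\int_L\eta^2W|\nabla b|^2\le8\int_LW|\nabla\eta|^2+36\int_L\eta^2W+\frac1{100}\int_L\eta^2W|\nabla b|^2.$$

Since $W\le\omega$, this and (5.17) yield

$$\int_L\eta^2W\Big(\frac{|\nabla b|^2}{400}-1\Big)\le CM.\tag{5.18}$$

Next, test $\Delta y_1=0$ with $\eta^2\omega\,\psi'(y_1)\psi(s)$:

$$\int_L\eta^2\omega\,\psi''(y_1)\psi(s)|\nabla y_1|^2+\int_L\eta^2W\Big(|\nabla y_1|^2+\frac{\nabla y_1\cdot\nabla b}{20}\Big)=-\int_L\psi'(y_1)\psi(s)\,\nabla y_1\cdot\nabla(\eta^2\omega).$$

By (5.15), (5.16) and the volume bound in Proposition 5.2, the right side is at most $Ce^{-M}M^n\le C$. For the same reason, replacing $|\nabla y_1|^2$ by $1$ on the left costs at most $C$. Using $t-1\le(t^2-1)/2$ and (5.18), we obtain

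$$\int_L\eta^2\omega\,\psi''(y_1)\psi(s)\le C+\int_L\eta^2W\Big(\frac{|\nabla b|}{20}-1\Big)\le CM.$$

The function $s$ is subharmonic, so $\psi(s)$ is nonnegative and subharmonic. On the part of $L$ inside the unit ball of $\mathbb R^{2n}$ we have $\eta^2\omega\,\psi''(y_1)\ge c$. The mean value inequality on the minimal submanifold $L$ therefore gives

$$s(0)\le\psi(s(0))\le CM.$$

Hence $b(0)\le CM$. Finally,

$$e^{b(0)}=\cos\alpha+\lambda_1(0)\sin\alpha,\qquad\sin\alpha\ge e^{-CM},$$

so $\lambda_1(0)\le e^{CM}$. This completes the proof of Theorem 1. ∎

## 6. Sharpness

**The exponent.** For $\Theta\ge\pi/2$, Mooney and Shankar [MS, Theorem 1.3] construct smooth convex solutions showing that exponential dependence on $\|Du\|_{L^\infty(B_1)}$ cannot be improved. Since $\operatorname{osc}_{B_1}u\le2\|Du\|_{L^\infty(B_1)}$, the linear exponent in (1.2) is optimal for these phases, which include the critical and supercritical ones. For $\Theta<\pi/2$, admissibility already gives $\lambda_1\le\tan\Theta$.

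**The hypothesis.** For every $n\ge3$ there is an $(n-2)$-convex viscosity solution that is not $C^1$.

By [MS, Theorem 1.2], for each small $\epsilon>0$ there is a three-dimensional viscosity solution $v\notin C^1$ with phase $\pi/2-\epsilon$ and $D^2v\ge-\epsilon I$. Put

$$u(x',x'')=v(x')+\tfrac12|x''|^2,\qquad(x',x'')\in\mathbb R^3\times\mathbb R^{n-3}.$$

Take a quadratic touching $u$ from above, and add an arbitrarily small positive multiple of $I$ to its Hessian. Subtract $|x''|^2/2$ and minimize in $x''$. This shows that the perturbed Hessian dominates $A\oplus I$, where $A$ is the Hessian of a quadratic touching $v$ from above. The symmetric argument applies from below. So $u$ solves (1.1) with phase $\pi/2-\epsilon+(n-3)\pi/4$.

For the upper test functions, $A\ge-\epsilon I$ and $F(A)\ge\pi/2-\epsilon$, so $\lambda_1(A)\ge1/2$. The eigenvalues of $A\oplus I$ therefore dominate the list $(1,\dots,1,\frac12,-\epsilon,-\epsilon)$. For small $\epsilon$, this list lies in the Gårding cone $\{\sigma_1,\dots,\sigma_{n-2}>0\}$, which is stable under increasing entries. Thus $u$ is $(n-2)$-convex and is not $C^1$.
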